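\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\cal O}}
\newcommand{\Sym}{\mathop{\rm Sym}\nolimits}

\begin{document}

\begin{center}
\large \bf Subvarieties of minimal degree\\
on general complete intersections
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\vspace{0.5cm}

\begin{quote}\small
Let $X\subset\PP^{n+c}$ be a Zariski general complete intersection of
multidegree $(d_1,\dots,d_c)$. We prove that if all $d_i\geqslant 8n-4$,
then every subvariety of positive dimension on $X$ has degree at least
$d_1\cdots d_c$, with equality only for linear sections. The bound on
the degrees does not depend on $c$ and is optimal up to a factor of four.
For arbitrary degrees we show that a subvariety of codimension $k<n$ on
$X$ has degree at least $4^{-k}d_1\cdots d_c$, and that the constant
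$4^{-k}$ is sharp.

Bibliography: 18 titles.
\end{quote}\vspace{0.3cm}

\noindent Key words: complete intersection, degree of a curve, normal
bundle, Harder--Narasimhan filtration, gonality.\vspace{0.3cm}

\noindent MSC: 14M10, 14H50, 14H60, 14C25

\section*{Introduction}

{\bf 0.1. Statement of the main result.} This paper is concerned with the
least possible degree of a curve, or of any subvariety of positive
dimension, on a general complete intersection over ${\mathbb C}$. Fix
integers $n\geqslant 2$, $c\geqslant 1$ and
$2\leqslant d_1\leqslant\dots\leqslant d_c$. Set $N=n+c$,
$V={\mathbb C}^{N+1}$, and let $\PP=\PP^N$ be the space of lines in $V$.
Write $S_d$ for the space of forms of degree $d$ on $V$, and
$$
B=S_{d_1}\oplus\dots\oplus S_{d_c}.
$$
Let $B^{\circ}\subset B$ be the open set of tuples $f=(f_1,\dots,f_c)$
for which the scheme
$$
X=X_f=\{f_1=\dots=f_c=0\}\subset\PP
$$
is smooth of dimension $n$. Its degree is $D=d_1\cdots d_c$. Subvarieties
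are always closed, irreducible and reduced. A subvariety $Z\subset X$ of
codimension $k$ is a {\it linear section} if $Z=X\cap\Lambda$ as schemes
for a linear subspace $\Lambda\subset\PP$ of codimension $k$. In that case
$\deg Z=D$.\vspace{0.1cm}

For $k<n/2$ the Lefschetz theorem shows that $D$ divides the degree of
every subvariety of codimension $k$. For $k>n/2$ the cohomology of $X$
puts no restriction on the degree. Nevertheless, Griffiths and Harris
\cite{GH} conjectured that the divisibility holds for curves on a very
general hypersurface of degree at least 6 in $\PP^4$. The first question
which their conjecture raises for complete intersections is the following
one.\vspace{0.1cm}

{\bf Problem 0.1.} {\it How large must the degrees $d_i$ be in order that
a general $X$ contain no subvariety of positive dimension and degree less
than $D$? Is a bound depending on $n$ alone sufficient, and can it be
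taken linear in $n$? Which subvarieties have degree exactly
$D$?}\vspace{0.1cm}

Chen, Church and Zhao \cite{CCZ} proved that $D$ is the least degree once
all $d_i$ exceed a large constant depending on both $n$ and $c$. A bound
depending on $n$ alone has to be at least $2n$, because a hypersurface of
dimension $n$ and degree at most $2n-1$ contains a line. Our main result
gives a linear bound and describes the extremal subvarieties. It also
estimates the codimension of the set of exceptions.\vspace{0.1cm}

{\bf Theorem 0.1.} {\it Let $1\leqslant k\leqslant n-1$ and
$b\geqslant 0$ be integers such that
$$
d_1\geqslant 4(2k+1+b).
$$
There is a closed subset of $B$ of codimension at least $b+1$ such that,
for every $f\in B^{\circ}$ outside it, every subvariety $Z\subset X_f$ of
codimension $k$ with
\begin{equation}\label{range}
\deg Z\leqslant\frac43\,(d_1-2k-1-b)\,d_2\cdots d_c
\end{equation}
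is a linear section.}\vspace{0.1cm}

The assumption on $d_1$ says exactly that the right hand side of
(\ref{range}) is at least $D$. Taking $b=0$ and all $k\leqslant n-1$, we
get the following.\vspace{0.1cm}

{\bf Corollary 0.1.} {\it Let $d_1\geqslant 8n-4$, with $c$ arbitrary. On
a Zariski general $X$ every subvariety of positive dimension has degree
at least $d_1\cdots d_c$. Equality holds if and only if the subvariety is
a linear section.}\vspace{0.1cm}

The best bound depending on $n$ alone therefore lies between $2n$ and
$8n-4$. We do not determine its exact value, and we prove nothing about
divisibility of degrees beyond the range (\ref{range}).\vspace{0.3cm}

{\bf 0.2. Equations of arbitrary degrees.} In Theorem 0.1 it would not be
enough to assume that the largest degree is large. For example, a smooth
quadric in $\PP^5$ contains planes, so a general threefold of multidegree
$(2,d)$ contains curves of degree $d=D/2$. We show that small degrees can
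cost only a bounded factor.\vspace{0.1cm}

Let $m\geqslant 0$ be an integer. Apply the following operation $m$ times
to the sequence $(d_1,\dots,d_c)$: subtract 1 from the first term which
is greater than 1, if there is one. The result is a non-decreasing
sequence $(d^{(m)}_1,\dots,d^{(m)}_c)$ of positive integers with
\begin{equation}\label{partial}
d^{(m)}_1+\dots+d^{(m)}_j=\max\{j,\ d_1+\dots+d_j-m\},\qquad
1\leqslant j\leqslant c.
\end{equation}
Denote the product of its terms by $D(m)$. One operation divides the
product by at most 2, so $D(m)\geqslant 2^{-m}D$. If $d_1>m$, then
$D(m)=(d_1-m)d_2\cdots d_c$.\vspace{0.1cm}

{\bf Theorem 0.2.} {\it Let $1\leqslant k\leqslant n-1$ and
$b\geqslant 0$, and let the multidegree be arbitrary. There is a closed
subset of $B$ of codimension at least $b+1$ such that, for every
$f\in B^{\circ}$ outside it, every subvariety $Z\subset X_f$ of
codimension $k$ satisfies
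$$
\deg Z\geqslant D(2k+b).
$$
In particular, $\deg Z\geqslant 4^{-k}d_1\cdots d_c$ on a Zariski general
$X$.}\vspace{0.1cm}

The constant $4^{-k}$ cannot be improved for any $k$: a complete
intersection of $2k$ quadrics of dimension $k+1$ has degree $4^k$ and
contains a line \cite{DM}.\vspace{0.3cm}

{\bf 0.3. The structure of the paper.} Both theorems reduce to the case
of a curve. In Section 1 we bound from below two invariants of a
projective curve, its degree $\delta$ and its gonality $g$, by products
of Harder--Narasimhan slopes of normal bundles.\vspace{0.1cm}

In Section 2 we estimate these slopes for a curve which deforms together
with $X$. If the curve does not lie in a linear space of dimension $c+1$,
both products gain a factor $1+g/\delta$.\vspace{0.1cm}

In Section 3 we play the two bounds against each other. When $g/\delta$
is large, the extra factor makes the degree large. When $g/\delta$ is
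small, the lower bound for $g$ does the same. This gives Theorem 0.1.
Theorem 0.2 needs only the bound for the degree.\vspace{0.3cm}

{\bf 0.4. Historical remarks.} Koll\'ar \cite{Ko} obtained divisibility
results for degrees of curves on very general hypersurfaces by
degeneration. Paulsen \cite{Pa} refined that method and proved the
Griffiths--Harris conjecture for infinitely many degrees. Curves of low
degree on general hypersurfaces in $\PP^4$ were described by Wu
\cite{Wu}. Subvarieties of low degree on hypersurfaces of large degree are
studied in \cite{HKM,CY}.\vspace{0.1cm}

For complete intersections the closest work is \cite{CCZ}, which proceeds
by degeneration. Besides the result quoted above, it contains an explicit
lower bound for the degree of a curve, in which about $2n$ is subtracted
from {\it each} of the $d_i$. In Theorem 0.2, for curves on a general $X$,
the number $2n-2$ is subtracted only once.\vspace{0.1cm}

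The infinitesimal argument of Subsection 2.2 is that of Clemens, Ein and
Voisin \cite{Cl,Ein,Vo}, who used it to bound the genus; see \cite{BP} for
recent work on complete intersections along those lines. Counting sections
by their order of vanishing along a subvariety with ample normal bundle,
as in Subsection 1.2, goes back to Hartshorne \cite{Ha}; see also
\cite{Bo}. What we need from that count is its exact leading coefficient.

\section{Products of slopes}

This section does not involve the complete intersection $X$. We recall
some facts about vector bundles on curves (Subsection 1.1) and prove a
general inequality for the slopes of a normal bundle (Subsection 1.2).
Then we apply it in $\PP$ and in $\PP\times\PP^1$
(Subsection 1.3).\vspace{0.3cm}

{\bf 1.1. Bundles on a curve.} Let $C$ be a smooth connected projective
curve and $F$ a vector bundle of rank $r$ on $C$. The {\it slopes}
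$$
\lambda_1\leqslant\dots\leqslant\lambda_r
$$
of $F$ are the slopes of the semistable factors of its Harder--Narasimhan
filtration, each repeated as many times as the rank of the factor. We use
three standard facts.

\begin{itemize}
\item[(F1)] If $q=r$ or $\lambda_q<\lambda_{q+1}$, then $F$ has a
quotient bundle of rank $q$ and degree $\lambda_1+\dots+\lambda_q$.

\item[(F2)] In characteristic zero, duals, tensor products and symmetric
powers of semistable bundles are semistable \cite[Section 6.4]{La}. Hence
$\Sym^jF^{\vee}$ has a filtration with semistable factors whose slopes,
repeated according to rank, are the numbers $-\sum\alpha_i\lambda_i$ with
$\alpha\in{\mathbb Z}^r_{\geqslant 0}$ and $\sum\alpha_i=j$.

\item[(F3)] A semistable bundle of rank $s$ and slope $\lambda$ has no
non-zero sections if $\lambda<0$. If $\lambda\geqslant 0$, then
$h^0\leqslant s(\lambda+1)$, as one sees by twisting down by
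$\lfloor\lambda\rfloor+1$ points.
\end{itemize}

{\bf Lemma 1.1.} {\it Let $0<a_1\leqslant\dots\leqslant a_r$ be real
numbers. Suppose that, for each $q$, every quotient bundle of $F$ of rank
$q$ has degree at least $a_1+\dots+a_q$. Then all slopes of $F$ are
positive and $\lambda_1\cdots\lambda_r\geqslant a_1\cdots
a_r$.}\vspace{0.1cm}

{\bf Proof.} Put $\sigma(q)=\sum_{i\leqslant q}(\lambda_i-a_i)$. This
function is non-negative at $q=0$ and at the values of $q$ listed in (F1).
Between two consecutive such values it is concave, since there $\lambda_i$
is constant and $a_i$ is non-decreasing. So $\sigma(q)\geqslant 0$ for all
$q$. In particular $\lambda_1\geqslant a_1>0$. From the inequality
$\log y\geqslant 1-1/y$ and summation by parts we get
$$
\sum_{i=1}^r\log\frac{\lambda_i}{a_i}\geqslant
\sum_{i=1}^r\frac{\lambda_i-a_i}{\lambda_i}=
\sum_{q=1}^{r-1}\sigma(q)
\left(\frac1{\lambda_q}-\frac1{\lambda_{q+1}}\right)
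+\frac{\sigma(r)}{\lambda_r}\geqslant 0.
$$
Q.E.D.\vspace{0.3cm}

{\bf 1.2. Counting sections along a curve.} For a non-constant morphism
$u\colon C\to Y$ to a smooth variety define the {\it normal bundle}
$$
N_u=(u^*T_Y/T_C)/\mbox{torsion}.
$$
Its dual $N_u^{\vee}$ is a subbundle of $u^*\Omega_Y$. The image $u(C)$ may
have arbitrary singularities.\vspace{0.1cm}

{\bf Proposition 1.1.} {\it Let $Y$ be a smooth projective variety of
dimension $r+1$, let $A$ be an ample line bundle on $Y$, and put
$a=\deg u^*A$. If the slopes $\lambda_1,\dots,\lambda_r$ of $N_u$ are
positive, then}
$$
(A^{r+1})\,\lambda_1\cdots\lambda_r\leqslant a^{r+1}.
$$

{\bf Proof.} Fix $t\geqslant 1$. Let $G^j\subset H^0(Y,A^{\otimes t})$ be
the space of sections having multiplicity at least $j$ at every point of
$u(C)$. These spaces form a decreasing filtration with zero intersection.
For $s\in G^j$ the terms of degree $j$ in the Taylor expansions of $s$ at
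the points $u(y)$, $y\in C$, form a regular section
$$
s_j\in H^0(C,\Sym^j(u^*\Omega_Y)\otimes u^*A^{\otimes t}).
$$
It vanishes if and only if $s\in G^{j+1}$.\vspace{0.1cm}

Near a smooth point of $u(C)$ the section $s$ belongs to the $j$-th power
of the ideal of $u(C)$. So on a dense open subset of $C$ the section $s_j$
takes values in $\Sym^jN_u^{\vee}\otimes u^*A^{\otimes t}$. Since this is
a subbundle, the same is true on all of $C$. Therefore
$$
h^0(Y,A^{\otimes t})\leqslant\sum_{j\geqslant 0}
h^0(C,\Sym^jN_u^{\vee}\otimes u^*A^{\otimes t}).
$$
By (F2) and (F3) the right hand side is at most
$$
\sum_{\alpha\in{\mathbb Z}^r_{\geqslant 0},\ \alpha\cdot\lambda\leqslant ta}
(ta-\alpha\cdot\lambda+1)=
t^{r+1}\int_{{\mathbb R}^r_{\geqslant 0}}
\max\{a-z\cdot\lambda,0\}\,dz+O(t^r).
$$
The integral equals $a^{r+1}/((r+1)!\,\lambda_1\cdots\lambda_r)$. On the
other hand,
$$
h^0(Y,A^{\otimes t})=\frac{(A^{r+1})}{(r+1)!}\,t^{r+1}+O(t^r).
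$$
It remains to let $t\to\infty$. Q.E.D.\vspace{0.3cm}

{\bf 1.3. The degree and the gonality.} The following notation is kept
for the rest of the paper. Let $\Gamma\subset\PP$ be an integral curve of
degree $\delta$, let $u\colon C\to\PP$ be its normalization, and put
$L=u^*\OO_{\PP}(1)$. Let $\varphi\colon C\to\PP^1$ be a non-constant
morphism of the least possible degree $g$. Set
$$
E=N_u,\qquad \widetilde E=N_{(u,\varphi)},\qquad\mbox{where }
(u,\varphi)\colon C\to\PP\times\PP^1 .
$$
These bundles have ranks $N-1$ and $N$. For a coherent sheaf $F$ on $C$
put $\rho(F)=\deg F/\delta$. For a bundle $F$ with slopes $\lambda_i$ put
$$
\pi(F)=\prod_i\frac{\lambda_i}{\delta}.
$$

{\bf Proposition 1.2.} (i) {\it If the slopes of $E$ are positive, then
$\pi(E)\leqslant\delta$.}

(ii) {\it If the slopes of $\widetilde E$ are positive, then
$\pi(\widetilde E)<3g$.}\vspace{0.1cm}

{\bf Proof.} For $Y=\PP$ and $A=\OO(1)$, Proposition 1.1 reads
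$\delta^{N-1}\pi(E)\leqslant\delta^N$. This is (i).\vspace{0.1cm}

For (ii) take $Y=\PP\times\PP^1$ and $A=\OO(Ng,\delta)$. Then
$$
(A^{N+1})=(N+1)(Ng)^N\delta,\qquad a=(N+1)g\delta,
$$
and the product of the slopes of $\widetilde E$ is
$\delta^N\pi(\widetilde E)$. Proposition 1.1 gives
$$
\pi(\widetilde E)\leqslant\left(1+\frac1N\right)^Ng<3g.
$$
Q.E.D.

\section{Quotients of the normal bundle}

In order to use Lemma 1.1 we need lower bounds for the degrees of
quotients of $E$ and $\widetilde E$. For quotients of small rank they come
from the Euler sequence (Subsection 2.1). For quotients of large rank they
come from varying the equations of $X$ (Subsections 2.2 and 2.3). In the
whole section $n=k+1$, so that curves have codimension $k$ in $X$ and
$N=k+c+1$.\vspace{0.3cm}

{\bf 2.1. The linear span.} Let $p$ be the codimension in $\PP$ of the
linear span of $\Gamma$, and set
$$
x=g/\delta .
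$$
A globally generated line bundle of positive degree on $C$ has two
sections without common zeros, so its degree is at least $g$. Applying
this to $L$, we see that $0<x\leqslant 1$.\vspace{0.1cm}

{\bf Lemma 2.1.} {\it Let $Q$ be a quotient bundle of rank $q$ of $E$ or of
$\widetilde E$. Then $\rho(Q)\geqslant q$. If $q>p$, then
$\rho(Q)\geqslant q+x$.}\vspace{0.1cm}

{\bf Proof.} The natural map $u^*T_{\PP}\to E$ is surjective. The natural
map $u^*T_{\PP}\to\widetilde E$ is generically surjective, because
$d\varphi\neq 0$. Replacing $Q$ by the image of $u^*T_{\PP}$ preserves the
rank and does not increase the degree. So we may assume that $Q$ is a
quotient of $u^*T_{\PP}$. The Euler sequence
$$
0\to L^{-1}\to V\otimes\OO_C\to u^*T_{\PP}\otimes L^{-1}\to 0
$$
then gives a surjection $V\otimes\OO_C\to Q\otimes L^{-1}$ which kills
$L^{-1}$. It defines a morphism $\gamma$ from $C$ to a Grassmannian. The
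pull-back of the Pl\"ucker bundle is $\det(Q\otimes L^{-1})$. It is
globally generated of degree $(\rho(Q)-q)\delta$, whence
$\rho(Q)\geqslant q$.\vspace{0.1cm}

If $\gamma$ is constant, then a fixed subspace of codimension $q$ in $V$
contains all the lines $u(y)$, $y\in C$, and so $q\leqslant p$. Thus for
$q>p$ the degree $(\rho(Q)-q)\delta$ is positive, and hence at least $g$.
Q.E.D.\vspace{0.3cm}

{\bf 2.2. Varying the equations.} Let ${\cal T}(\delta,p)$ be the set of
pairs $(f,\Gamma)$, where $f\in B^{\circ}$ and $\Gamma\subset X_f$ is an
integral curve of degree $\delta$ whose span has codimension $p$ in $\PP$.
It is locally closed in the product of $B^{\circ}$ and the Hilbert scheme
of $\PP$. It is of finite type, since integral curves of a given degree
have bounded arithmetic genus. We give it the reduced structure. The group
$GL(V)$ acts on it, compatibly with the projection to $B$.\vspace{0.1cm}

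{\bf Definition 2.1.} The pair $(\delta,p)$ is {\it $b$-admissible} if
${\cal T}(\delta,p)$ is non-empty and the closure of its image in $B$ has
codimension at most $b$.\vspace{0.1cm}

{\bf Proposition 2.1.} {\it If $(\delta,p)$ is $b$-admissible, then there
is a point $(f,\Gamma)\in{\cal T}(\delta,p)$ such that for
$1\leqslant j\leqslant c$ every quotient bundle $Q$ of $E$ of rank $k+j$
satisfies}
\begin{equation}\label{large}
\rho(Q)\geqslant d_1+\dots+d_j-k-b.
\end{equation}

{\bf Proof.} Choose an irreducible component $T$ of ${\cal T}(\delta,p)$
whose image in $B$ has closure of codimension at most $b$. As $GL(V)$ is
connected, it preserves $T$. Let ${\cal C}$ be the normalization of the
universal curve over $T$. Over a dense smooth open subset of $T$ the
morphism ${\cal C}\to T$ is smooth, and its fibres are the normalizations
of the curves of the family. Take a general point $t=(f,\Gamma)$ of that
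subset, and let $U$ be the tangent space to $T$ at $t$. By generic
smoothness, the image $W$ of the differential $U\to B$ has codimension
$b'\leqslant b$. Let $U_0$ be the kernel of this
differential.\vspace{0.1cm}

Put $R=L^{d_1}\oplus\dots\oplus L^{d_c}$. Since $X_f$ is smooth, the
differentials of the $f_i$ give an exact sequence
\begin{equation}\label{normal}
0\to E_X\to E\to R\to 0,
\end{equation}
where $E_X$ is the normal bundle of the map $C\to X_f$. It has rank
$k$.\vspace{0.1cm}

We have $T_{\cal C}|_C/T_C=U\otimes\OO_C$, so the differential of the map
${\cal C}\to\PP$ induces a homomorphism
$$
\kappa\colon U\otimes\OO_C\to E.
$$
The vectors in $U$ tangent to the orbit $GL(V)\cdot t$ are sent to the
classes of the global vector fields on $\PP$. Hence $\kappa$ is
surjective. Differentiating the relation ``$f$ vanishes on $\Gamma$''
along $T$, we find that the composition of $\kappa$ with $E\to R$ is, up
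to sign, the composition
$$
U\otimes\OO_C\to W\otimes\OO_C\subset B\otimes\OO_C
\stackrel{\rm ev}{\longrightarrow}R,
$$
where ev is evaluation of forms. In particular, $W\otimes\OO_C\to R$ is
surjective.\vspace{0.1cm}

Let $M_W\subset M$ be the kernels of ev on $W\otimes\OO_C$ and on
$B\otimes\OO_C$. Then $M/M_W\cong(B/W)\otimes\OO_C$. Choose a splitting
$U\cong U_0\oplus W$ and set
$$
{\cal K}=(U_0\otimes\OO_C)\oplus M_W\ \subset\
{\cal K}'=(U_0\otimes\OO_C)\oplus M.
$$
Then ${\cal K}=\kappa^{-1}(E_X)$ maps onto $E_X$, and ${\cal K}'/{\cal K}$
is trivial of rank $b'$.\vspace{0.1cm}

The bundle ${\cal K}'\otimes L$ is globally generated. Indeed, let
$z_0,\dots,z_N$ be coordinates on $V$. The forms of degree $d$ vanishing
at a point $(y_0:\dots:y_N)$ are spanned by the forms
$(y_iz_l-y_lz_i)h$ with $h\in S_{d-1}$. These expressions are linear in
$y$, so they define global sections of $M\otimes L$, which generate every
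fibre.\vspace{0.1cm}

Now let $Q'$ be a quotient bundle of $E_X$ of rank $s$, and write
$Q'={\cal K}/{\cal A}$. The bundle ${\cal K}'/{\cal A}$ has rank $s+b'$ and
the same degree as $Q'$. Its twist by $L$ is globally generated, and so
has non-negative degree. Therefore
\begin{equation}\label{inside}
\rho(Q')\geqslant -s-b.
\end{equation}

Finally, let $Q$ be a quotient bundle of $E$ of rank $k+j$. Let
$Q'\subset Q$ be the image of $E_X$, and let $s\leqslant k$ be its rank.
By (\ref{normal}), the sheaf $Q/Q'$ is a quotient of $R$, of rank
$l=k+j-s\geqslant j$. The determinant of $Q/Q'$ modulo torsion receives a
non-zero map from one of the line bundle summands of $\bigwedge^lR$. Hence
$$
\rho(Q/Q')\geqslant d_1+\dots+d_l\geqslant d_1+\dots+d_j.
$$
Adding (\ref{inside}) and using $s\leqslant k$, we obtain (\ref{large}).
Q.E.D.\vspace{0.3cm}

{\bf 2.3. The graph of the pencil.} The estimate (\ref{large}) carries
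over to $\widetilde E$, with the rank shifted by one.\vspace{0.1cm}

{\bf Proposition 2.2.} {\it Let $(f,\Gamma)$ be as in Proposition 2.1.
For $1\leqslant j\leqslant c$ every quotient bundle $Q$ of $\widetilde E$
of rank $k+1+j$ satisfies}
\begin{equation}\label{graph}
\rho(Q)\geqslant 2x+d_1+\dots+d_j-k-b.
\end{equation}

{\bf Proof.} The projection $\PP\times\PP^1\to\PP$ induces a surjection
$\widetilde E\to E$, whose kernel $J$ is a line bundle. The natural map
$\varphi^*T_{\PP^1}\to\widetilde E$ takes values in $J$, and it is
non-zero because $du\neq 0$. So $\deg J\geqslant 2g$, that is,
$\rho(J)\geqslant 2x$.\vspace{0.1cm}

If the map $J\to Q$ is non-zero, it is injective. Then $Q/J$ modulo
torsion is a quotient bundle of $E$ of rank $k+j$, and (\ref{graph})
follows from (\ref{large}). If the map is zero, then $Q$ is a quotient of
$E$, so $j<c$. In this case (\ref{large}) gives
$$
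\rho(Q)\geqslant d_1+\dots+d_{j+1}-k-b,
$$
which suffices since $d_{j+1}\geqslant 2\geqslant 2x$. Q.E.D.

\section{Subvarieties of low degree}

Here we prove Theorems 0.1 and 0.2. We derive numerical restrictions on
admissible pairs (Subsection 3.1), deduce both theorems for curves
(Subsection 3.2), and pass to subvarieties of higher dimension
(Subsection 3.3). Until Subsection 3.3 we keep the assumption
$n=k+1$.\vspace{0.3cm}

{\bf 3.1. Admissible pairs.} Below, Lemma 1.1 is always applied with all
degrees divided by $\delta$.\vspace{0.1cm}

{\bf Proposition 3.1.} {\it Let $(\delta,p)$ be $b$-admissible.}

(i) {\it We have $\delta\geqslant D(2k+b)$.}

(ii) {\it If $d_1\geqslant 2k+b+3$, then $p\leqslant k$.}

(iii) {\it If $d_1\geqslant 2k+b+3$ and $p\leqslant k-1$, then}
$$
\delta>\frac43\,(d_1-2k-1-b)\,d_2\cdots d_c .
$$

{\bf Proof.} Choose $(f,\Gamma)$ as in Proposition 2.1.\vspace{0.1cm}

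(i) Put $m=2k+b$ and consider the non-decreasing sequence
$$
\underbrace{1,\dots,1}_{k},\ d^{(m)}_1,\ \dots,\ d^{(m)}_c .
$$
By (\ref{partial}), the sum of its first $k+j$ terms is
$$
\max\{k+j,\ d_1+\dots+d_j-k-b\}.
$$
So Lemma 2.1 and (\ref{large}) show that Lemma 1.1 applies to $E$ with
this sequence. By Proposition 1.2 (i),
$\delta\geqslant\pi(E)\geqslant D(m)$.\vspace{0.1cm}

(ii) Suppose that $\Gamma$ lies in a linear subspace of codimension $k+1$.
The normal bundle of this subspace pulls back to a quotient
$L^{\oplus(k+1)}$ of $E$. Then (\ref{large}) with $j=1$ gives
$k+1\geqslant d_1-k-b$, contrary to the assumption.\vspace{0.1cm}

(iii) Put $\Pi=(d_1-2k-1-b)d_2\cdots d_c$. Consider first the sequence
$$
\underbrace{1,\dots,1}_{k-1},\ \ 1+x,\ \ d_1-2k-b-x,\ \ d_2,\ \dots,\ d_c .
$$
It is non-decreasing, because $x\leqslant 1$ and $d_1\geqslant 2k+b+3$.
The sum of its first $q$ terms equals $q$ for $q<k$, equals $k+x$ for
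$q=k$, and equals $d_1+\dots+d_j-k-b$ for $q=k+j$. Since $k>p$, Lemma 2.1
and (\ref{large}) show that Lemma 1.1 applies to $E$. Together with
Proposition 1.2 (i) this gives
\begin{equation}\label{first}
\delta\geqslant\pi(E)\geqslant(1+x)\,\Pi .
\end{equation}

Next consider the sequence
$$
\underbrace{1,\dots,1}_{k},\ \ 1+x,\ \ d_1-2k-1-b+x,\ \ d_2,\ \dots,\ d_c ,
$$
which is also non-decreasing. The sum of its first $q$ terms equals $q$
for $q\leqslant k$, equals $k+1+x$ for $q=k+1$, and equals
$2x+d_1+\dots+d_j-k-b$ for $q=k+1+j$. By Lemma 2.1 and (\ref{graph}),
Lemma 1.1 applies to $\widetilde E$. Together with Proposition 1.2 (ii)
this gives
\begin{equation}\label{second}
3x\delta=3g>\pi(\widetilde E)\geqslant(1+x)\,\Pi .
\end{equation}

If $x>1/3$, then $\delta>\frac43\Pi$ by (\ref{first}). If
$x\leqslant 1/3$, then by (\ref{second})
$$
\delta>\frac13\left(1+\frac1x\right)\Pi\geqslant\frac43\,\Pi .
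$$
Q.E.D.\vspace{0.3cm}

{\bf 3.2. The case of curves.} Let $\Sigma\subset B$ be the union of the
closures of the images of the sets ${\cal T}(\delta,p)$, taken over all
pairs with $\delta\leqslant 2D$ which are not $b$-admissible. This union
is finite. So $\Sigma$ is closed and has codimension at least $b+1$.
Let $f\in B^{\circ}\setminus\Sigma$ and $X=X_f$. By construction, the pair
$(\delta,p)$ of every integral curve of degree at most $2D$ on $X$ is
$b$-admissible.\vspace{0.1cm}

Since $D(2k+b)\leqslant D$, Proposition 3.1 (i) now proves Theorem 0.2 for
$n=k+1$.\vspace{0.1cm}

Assume that $d_1\geqslant 4(2k+1+b)$. Then all parts of Proposition 3.1
apply, and
$$
D\leqslant\frac43\,\Pi\leqslant 2D,\qquad
D(2k+b)=(d_1-2k-b)\,d_2\cdots d_c>\frac D2 .
$$
We conclude that
\begin{itemize}
\item[$(*)$] every integral curve on $X$ of degree at most $\frac43\Pi$
has degree greater than $D/2$ and spans a linear subspace of codimension
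exactly $k$.
\end{itemize}
Let $\Gamma$ be such a curve and $\Lambda\cong\PP^{c+1}$ its span. Every
irreducible component of $X\cap\Lambda$ has dimension at least 1. By the
B\'ezout inequality \cite[Example 12.3.1]{Fu}, the degrees of the
components, whatever their dimensions, add up to at most $D$. If some
component had dimension at least 2, its section by a general linear
subspace of suitable dimension would be an integral curve of degree at
most $D$, lying in a subspace of codimension $k+1$ in $\PP$. This
contradicts $(*)$.\vspace{0.1cm}

Thus $X\cap\Lambda$ is a complete intersection curve of degree $D$. By
$(*)$ each of its components has degree greater than $D/2$. So it has a
single component, which has multiplicity one. A complete intersection has
no embedded points, so $X\cap\Lambda=\Gamma$ as schemes. This proves
Theorem 0.1 for $n=k+1$.\vspace{0.3cm}

{\bf 3.3. End of the proof of Theorems 0.1 and 0.2.} Now let $n>k+1$. Put
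$V'={\mathbb C}^{k+c+2}$. Let $B'$ be the space of tuples of forms of
degrees $d_1,\dots,d_c$ on $V'$, and let $\Sigma'\subset B'$ be the closed
set constructed in Subsection 3.2. Fix a linear embedding
$\iota_0\colon V'\to V$. The restriction map $B\to B'$,
$f\mapsto f\circ\iota_0$, is linear and surjective. So the preimage
$\Sigma$ of $\Sigma'$ is closed of codimension at least $b+1$ in
$B$.\vspace{0.1cm}

Take $f\in B^{\circ}\setminus\Sigma$ and a subvariety $Z\subset X=X_f$ of
codimension $k$, with linear span $\Lambda$. The condition
$f\circ\iota\notin\Sigma'$ on a linear embedding $\iota\colon V'\to V$ is
open, and it holds for $\iota_0$. Hence it holds for a general $\iota$.
Let $P\subset\PP$ be the linear subspace corresponding to such an $\iota$.
Recall that a general hyperplane section of a subvariety of dimension at
least 2 is integral, and spans the corresponding hyperplane of the span of
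that subvariety \cite[Proposition 18.10]{Har}. By this and Bertini's
theorem, $X\cap P$ is a smooth complete intersection of dimension $k+1$,
and $\Gamma=Z\cap P$ is an integral curve of degree $\deg Z$ with span
$\Lambda\cap P$. The results of Subsection 3.2 apply to
$\Gamma\subset X\cap P$. In particular $\deg Z\geqslant D(2k+b)$, which
proves Theorem 0.2.\vspace{0.1cm}

Under the assumptions of Theorem 0.1, the subspace $\Lambda\cap P$ has
codimension $k$ in $P$, and $X\cap\Lambda\cap P=\Gamma$. So $\Lambda$ has
codimension $k$ in $\PP$, and $\deg Z=D$. Every irreducible component of
$X\cap\Lambda$ has dimension at least $n-k$. A component different from
$Z$ would therefore meet the general subspace $P$ at a point outside $Z$,
which is impossible. Hence $X\cap\Lambda$ is a complete intersection of
degree $D$ supported on $Z$. As $\deg Z=D$, it coincides with $Z$ as a
scheme.\vspace{0.1cm}

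Q.E.D. for Theorem 0.1.

\end{document}
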